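\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,booktabs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PGL}{PGL}

\title{Non-isotrivial curves over $\CC(t)$ with many rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Rational points, curves over function fields, uniformity, Chebyshev polynomials}

\begin{document}

\begin{abstract}
For every $g\geq 2$ we exhibit a non-isotrivial curve of genus $g$ over $\CC(t)$ with at least $44(g+1)$ rational points. Thus the Brumer--Mestre bound $16(g+1)$ can be exceeded in every genus by a family over the projective line. We also construct curves with at least $44g+23$ points and no automorphism besides the hyperelliptic involution, and smooth plane curves of every degree $d\geq 4$ with at least $5d^2$ points. As an application, over a suitable number field the curves with this many rational points are at least polynomially many when counted by height.
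\end{abstract}

\maketitle

\section{Introduction}

A non-isotrivial curve of genus $g\geq 2$ over a complex function field has finitely many rational points, by the theorem of Manin and Grauert \cite{Man,Gra}. By Faltings' theorem the same holds for any curve of genus $g\geq2$ over a number field. How large these finite sets can be is much less understood. For a number field $K$, let $N(g,K)$ be the supremum of the integers $N$ such that infinitely many geometric isomorphism classes of genus $g$ curves contain a curve over $K$ with at least $N$ rational points. Put $N(g)=\sup_K N(g,K)$. Caporaso, Harris and Mazur proved that the strong Lang conjecture implies the finiteness of $N(g)$ \cite{CHM97}, and in \cite{CHM95} they posed the problem of finding lower bounds. Uniformity over function fields is studied in \cite{Cap02}.

Lower bounds come from non-isotrivial families with many sections over a curve of genus zero or one. The published bound that holds in every genus is
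\[N(g)\geq 16(g+1),\]
due to Brumer and Mestre, see \cite{CHM95} and the surveys \cite{Cap03,Elk}. One way to reach this number is the following. Fix a polynomial $F$ of degree $2g+2$ and general constants $a_1,\dots,a_k$. The curve $y^2=(a_1-c)(F(x)-c)$ has $4k(g+1)$ points with $F(x)\in\{a_1,\dots,a_k\}$, and they are rational once all the ratios $(a_i-c)/(a_1-c)$ are squares. The curve parametrizing such $c$ has genus zero for $k\leq 3$, genus one for $k=4$, and larger genus afterwards. This gives $12(g+1)$ sections over the projective line and $16(g+1)$ over an elliptic curve. The better published bounds that we know of concern finitely many genera. They use surfaces with many lines or special K3 surfaces, as in Elkies' bound $N(2)\geq 150$, see \cite{Elk}.

In this paper we show that the slope $16$ is not optimal, and that a rational base suffices to exceed it.

\begin{theorem}[{Theorem \ref{thm:main}}]\label{intro:main}
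Let $g\geq 2$ and $n=g+1$. The curve
\[w^2=4(t^{12n}+1)(z^{2n}+1)+9t^{6n}z^n\]
over $\CC(t)$ has genus $g$, is not isotrivial, and has at least $44(g+1)$ rational points.
\end{theorem}

Curves of the form $w^2=a(z^{2n}+1)+bz^n$ already occur in Brumer's construction. Of our points, $12(g+1)$ have constant coordinate $z$ and arise from the mechanism recalled above. On the remaining $32(g+1)$ points $z$ is a non-constant monomial in $t$. Looking for points with monomial coordinates in a Kummer tower is a known idea. It is related to Shioda's study of Delsarte surfaces \cite{Shi}, and it was used by Concei\c{c}\~ao, Ulmer and Voloch to disprove uniformity in positive characteristic \cite{CUV}. Our contribution is a symmetric Laurent polynomial that becomes a square under twenty-two monomial substitutions (Proposition \ref{prop:22}).

The curves of Theorem \ref{intro:main} have at least $4(g+1)$ automorphisms, so their points fall in few orbits. Replacing $z^n$ by a Chebyshev polynomial removes these automorphisms and keeps the slope. Composite polynomials are used for a related purpose in \cite{Sur}.

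\begin{theorem}[{Theorem \ref{thm:rigid}}]
For every $g\geq 2$ there is a non-isotrivial hyperelliptic curve of genus $g$ over $\CC(t)$ with at least $44g+23$ rational points, whose geometric automorphism group has order two.
\end{theorem}

For smooth plane curves, the standard source of points is a pencil of plane sections of a surface with many lines \cite{CHM95}. The Fermat surface of degree $d$ has $3d^2$ lines, and smooth complex surfaces with more lines are known only in finitely many degrees \cite{BS}. We obtain the following.

\begin{theorem}[{Theorem \ref{thm:plane}}]
For every $d\geq 4$ there is a non-isotrivial smooth plane curve of degree $d$ over $\CC(t)$ with at least $5d^2$ rational points.
\end{theorem}

All these curves and points are defined over $\overline{\QQ}(t)$, so they can be specialized. Let $\nu(g)$ be defined like $N(g)$, counting the orbits of $\Aut_K(C)$ on $C(K)$ instead of the points. This quantity is introduced in \cite[\S 5]{CHM21}, where the bound $\nu(g)\geq 3g+5$ is given.

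\begin{corollary}[{Corollary \ref{cor:nf}}]
For every $g\geq 2$ there are a number field $K$ and $\delta>0$ with the following property. For $B$ large, at least $B^\delta$ points of $M_g(K)$ of height at most $B$ are represented by curves over $K$ with at least $44(g+1)$ rational points. In particular $N(g)\geq 44(g+1)$. Moreover, $\nu(g)\geq 22g+12$.
\end{corollary}

\begin{remark}
The polynomial count reflects the rationality of the base: a family over an elliptic curve contributes at most a power of $\log B$. We do not prove that the constants $44$ and $5$ are optimal. For $g=2$ our count is $132$, below the bound of Elkies.
\end{remark}

\subsection*{Outline}
Section \ref{sec:prelim} contains a criterion for non-isotriviality and the facts we need on Chebyshev polynomials. In Section \ref{sec:squares} we determine the monomial substitutions that turn the members of a pencil of Laurent polynomials into squares. We apply this to hyperelliptic curves in Section \ref{sec:hyp}, and we treat plane curves in Section \ref{sec:plane}. In Section \ref{sec:nf} we specialize to number fields.

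\section{Preliminaries}\label{sec:prelim}

\subsection{Curves over $\CC(t)$}
A curve given by an affine equation always means its smooth projective model. A curve over $\CC(t)$ is \emph{isotrivial} if, over an algebraic closure of $\CC(t)$, it is isomorphic to a curve defined over $\CC$. For a curve of genus $g\geq 2$ this means that the moduli map $\PP^1\to\overline{M}_g$ is constant, where $\overline M_g$ is the moduli space of stable curves \cite{DM}.

\begin{lemma}\label{lem:iso}
Let $U\subseteq\mathbb{A}^1_\CC$ be a non-empty open subset. Let $\mathcal{X}\to U$ be a family of stable curves of genus $g\geq 2$, with smooth generic fibre and at least one singular fibre. Let $\lambda\in\CC(t)$ be non-constant, and let $C$ be a curve over $\CC(t)$ that is geometrically isomorphic to the fibre $\mathcal{X}_\lambda$. Then $C$ is not isotrivial.
\end{lemma}

\begin{proof}
The moduli map $U\to\overline M_g$ meets both $M_g$ and the boundary, so it is not constant. The moduli map of $C$ is its composition with the dominant map $\lambda$.
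\end{proof}

\subsection{Chebyshev polynomials}
For $m\geq 1$ let $T_m\in\ZZ[x]$ be the monic polynomial of degree $m$ such that
\[T_m(v+v^{-1})=v^m+v^{-m}.\]
Its derivative has the $m-1$ simple roots $2\cos(j\pi/m)$, $1\leq j\leq m-1$. The corresponding critical values are $2(-1)^j$.

\begin{lemma}\label{lem:split}
Let $u=ct^{me}$ with $c\in\CC^*$ and $e\in\ZZ$, and suppose that $u^2\neq 1$. Then the equation $T_m(x)=u+u^{-1}$ has $m$ distinct solutions in $\CC(t)$.
\end{lemma}

\begin{proof}
The equation $v^m=u$ has the $m$ solutions $v=\gamma t^e$ with $\gamma^m=c$, and each of them gives a solution $x=v+v^{-1}$. If two distinct $v,v'$ gave the same $x$, then $vv'=1$, and hence $u^2=1$.
\end{proof}

\section{Square values of a Laurent polynomial}\label{sec:squares}

In this section we study the Laurent polynomials
\[\Phi_k(\tau,u)=(\tau+\tau^{-1})(u+u^{-1})+k,\qquad k\in\CC^*,\]
and we write $\Phi=\Phi_{9/4}$. They are invariant under inverting either variable and under exchanging the two variables. Let $L=\bigcup_{N\geq1}\CC(\tau^{1/N})$. A non-zero Laurent polynomial in $\tau^{1/N}$ is a square in $L$ if and only if all its roots in $\CC^*$ have even multiplicity.

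\begin{definition}
A \emph{monomial} is an element $u=c\tau^r$ of $L$ with $c\in\CC^*$ and $r\in\QQ$. It is \emph{admissible} for $\Phi_k$ if $\Phi_k(\tau,u)$ is a square in $L$.
\end{definition}

\begin{proposition}\label{prop:22}
Put $\tau=s^6$. There is a set $\mathcal{U}$ of $22$ distinct monomials $u=cs^e$, with $c\in\overline{\QQ}^*$ and $e$ even, such that $\Phi(s^6,u)$ is a non-zero square in $\overline{\QQ}(s)$ for every $u\in\mathcal U$. The set $\mathcal U$ is stable under $u\mapsto u^{-1}$ and does not contain $\pm1$.
\end{proposition}

\begin{table}[ht]
\caption{The set $\mathcal U$. Here $\tau=s^6$ and $\varepsilon=\pm 1$.}\label{tab:U}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{lllll}
\toprule
No. & $u$ & condition & $\Phi(\tau,u)$ & number\\
\midrule
I & $c$ & $c^2=-1$ & $\frac94$ & $2$\\
II & $c$ & $c+c^{-1}=\frac{9}{8}\varepsilon$ & $\frac98\varepsilon\,(s^3+\varepsilon s^{-3})^2$ & $4$\\
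III & $(a\tau)^{\pm1}$ & $a+a^{-1}+\frac94=2\varepsilon$ & $a^{-1}(a\tau+\varepsilon\tau^{-1})^2$ & $8$\\
IV & $\tau^{\pm3}$ & & $(\tau^2+\tau^{-2}+\frac12)^2$ & $2$\\
V & $(\omega s^2)^{\pm1}$ & $\omega^3=1$ & $(u^2+u^{-2}+\frac12)^2$ & $6$\\
\bottomrule
\end{tabular}
\end{table}

\begin{proof}
We take for $\mathcal U$ the monomials in Table \ref{tab:U}, and we verify the rows in turn.

In row I we have $u+u^{-1}=0$. In row II we have
\[\Phi=\tfrac98\varepsilon\,(\tau+\tau^{-1}+2\varepsilon)=\tfrac98\varepsilon\,(s^3+\varepsilon s^{-3})^2.\]
Since $\pm\frac98\notin\{0,2,-2\}$, this row contains four constants, all different from $\pm1$ and $\pm i$.

In row III we have
\[\Phi=a\tau^2+a^{-1}\tau^{-2}+a+a^{-1}+\tfrac94=a\tau^2+2\varepsilon+a^{-1}\tau^{-2}=a^{-1}(a\tau+\varepsilon\tau^{-1})^2.\]
The condition reads $a+a^{-1}\in\{-\frac14,-\frac{17}4\}$. It has four solutions, each giving two monomials.

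In row IV we have
\[\Phi=\tau^4+\tau^2+\tfrac94+\tau^{-2}+\tau^{-4}=(\tau^2+\tau^{-2}+\tfrac12)^2.\]
In row V we have $\tau=u^{\pm3}$, so the identity follows from row IV by exchanging the two variables.

The exponents of $s$ in the five rows are $0$, $0$, $\pm6$, $\pm18$ and $\pm2$. Hence the $22$ monomials are distinct and have even exponents. The remaining assertions can be read off the table.
\end{proof}

The next statement is not needed for the constructions. It shows that the constant $9/4$ is forced up to sign, and that Table \ref{tab:U} is complete.

\begin{proposition}\label{prop:sharp}
If $k\neq\pm\frac94$, then $\Phi_k$ has at most $14$ admissible monomials. If $k=\pm\frac94$, then it has exactly $22$.
\end{proposition}

\begin{proof}
Let $u=c\tau^r$ be admissible. If $r=0$, then $(c+c^{-1})(\tau+\tau^{-1})+k$ is constant or has a double root. So $c+c^{-1}\in\{0,\pm k/2\}$, which gives at most $6$ monomials. If $r=\pm1$, the computation for row III gives $c+c^{-1}+k=\pm2$, hence at most $8$ monomials.

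Suppose now that $r\notin\{0,\pm1\}$. After inverting $u$ we can write $r=p/q$ with $p\neq q$ positive and coprime, and $\tau=\theta^q$, $u=c\theta^p$. Assume first that $p>q$. Set $x=\theta^{-1}$ and $M=p+q>2q$. Then
\[c^{-1}x^M\Phi_k=1+x^{2q}+kc^{-1}x^M+c^{-2}x^{2p}+c^{-2}x^{2M}\]
is the square of a polynomial $h=\sum_{j=0}^Mh_jx^j$ with $h_0=1$ and $h_M\neq0$. Extracting the square root from each of the two ends gives
\begin{equation}\label{eq:ends}
h(x)\equiv(1+x^{2q})^{1/2}\equiv h_M^{-1}x^Mh(x^{-1})\pmod{x^M}.
\end{equation}
The second congruence gives $h_{M-2q}=h_M/2\neq0$, and then the first shows that $2q$ divides $M$. Hence $q=1$ and $M=2m$ with $m\geq2$.

Let $\beta_j=\binom{1/2}{j}$. By \eqref{eq:ends} we have $h_{2j}=\beta_j$ and $h_{2m-2j}=h_{2m}\beta_j$ for $0\leq j<m$. If $m\geq3$, this yields
\[\frac{5-2m}{2m-2}=\frac{\beta_{m-1}}{\beta_{m-2}}=\frac{h_{2m-2}}{h_{2m-4}}=\frac{\beta_1}{\beta_2}=-4,\]
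which has no integer solution. Therefore $m=2$, $p=3$ and $h=1+\frac12x^2+x^4$. Comparing coefficients, we find $c=\pm1$, $k=\frac94c$ and $u=c\tau^3$.

If $p<q$, we rescale $\theta$ and exchange the two variables. The same argument gives $\tau=c'u^3$ with $c'=\pm1$ and $k=\frac94c'$. So exponents $r\notin\{0,\pm1\}$ occur only for $k=\pm\frac94$, and then they contribute $2+6$ monomials. For $k=\frac94$ the resulting upper bound $22$ is attained by Proposition \ref{prop:22}. The case $k=-\frac94$ follows from $\Phi_{-k}(\tau,-u)=-\Phi_k(\tau,u)$.
\end{proof}

\section{Hyperelliptic curves}\label{sec:hyp}

We now pull back the double cover defined by $\Phi$ along a power map or a Chebyshev polynomial. Since the elements of $\mathcal U$ are monomials, a single cyclic cover of the $s$-line splits all the relevant fibres, and the base remains rational.

\begin{theorem}\label{thm:main}
Let $g\geq 2$ and $n=g+1$. The curve
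\[X_g\colon\quad w^2=4(t^{12n}+1)(z^{2n}+1)+9t^{6n}z^n\]
over $\CC(t)$ has genus $g$, is not isotrivial, and has at least $44(g+1)$ rational points. These points are defined over $\overline{\QQ}(t)$.
\end{theorem}

\begin{proof}
Put $s=t^n$ and $\tau=s^6$. Over an algebraic closure of $\CC(t)$, the curve $X_g$ is isomorphic to
\begin{equation}\label{eq:dihedral}
w^2=z^{2n}+\lambda z^n+1,
\end{equation}
where $\lambda=9\tau/(4\tau^2+4)$ is non-constant. Regard \eqref{eq:dihedral} as a family of double covers of $\PP^1$ over the $\lambda$-line. For $\lambda\neq\pm2$ the right-hand side has $2n$ distinct roots, so the fibre is smooth of genus $n-1=g$. For $\lambda=\pm2$ the fibre is $w^2=(z^n\pm1)^2$. This is a union of two smooth rational curves meeting transversally in $n\geq3$ points, so it is stable and singular. By Lemma \ref{lem:iso}, the curve $X_g$ is not isotrivial.

The equation of $X_g$ can be written as
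\[w^2=4\tau z^n\,\Phi(\tau,z^n).\]
Let $u=cs^e\in\mathcal U$. The equation $z^n=u$ has the $n$ solutions $z=\gamma t^e$ with $\gamma^n=c$. For each of them $\tau z^n=cs^{6+e}$ is a square in $\overline{\QQ}(t)$, because $e$ is even. Moreover $\Phi(\tau,z^n)$ is a non-zero square by Proposition \ref{prop:22}. So there are two rational points above each such $z$. Different elements of $\mathcal U$ give different values of $z$, and we obtain $22\cdot n\cdot2=44(g+1)$ distinct points.
\end{proof}

To control the automorphisms of the next family we use the following lemma.

\begin{lemma}\label{lem:aut}
Let $m\geq5$ be odd, and let $\mu$ be transcendental over $\CC$. Over an algebraic closure of $\CC(\mu)$, the curve $y^2=T_m(x)+\mu$ has exactly two automorphisms.
\end{lemma}

\begin{proof}
Write $-\mu=\sigma^m+\sigma^{-m}$ and $\eta=\sigma^{-2}$, so that $\eta$ is transcendental over $\CC$. After dividing $x$ by $\sigma$, the branch locus of the hyperelliptic map is
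\[\mathcal B=\{\infty\}\cup\{\zeta+\eta\zeta^{-1}\mid\zeta^m=1\}.\]
It suffices to show that a projective transformation $\varphi$ preserving $\mathcal B$ is the identity.

Let $\mathcal O$ be the localization of $\CC[\eta]$ at $(\eta)$. The points of $\mathcal B$ lie in $\PP^1(\mathcal O)$ and remain distinct modulo $\eta$. Since $\varphi$ is determined by the images of three of them, it lies in $\PGL_2(\mathcal O)$. Its reduction $\varphi_0$ permutes $\infty$ and the $m$-th roots of unity. It sends at least $m-1\geq3$ points of the unit circle to the unit circle, so it preserves this circle. Hence $\varphi_0$ fixes $\infty$, and so does $\varphi$.

The finite points of $\mathcal B$ have sum zero, so $\varphi(x)=\alpha x$ for some $\alpha\in\mathcal O^*$. The reduction $\alpha_0$ of $\alpha$ is an $m$-th root of unity, and
\[\alpha(\zeta+\eta\zeta^{-1})=\alpha_0\zeta+\eta\alpha_0^{-1}\zeta^{-1}\]
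whenever $\zeta^m=1$. That is, $(\alpha-\alpha_0)\zeta^2=\eta(\alpha_0^{-1}-\alpha)$ for all such $\zeta$. It follows that $\alpha=\alpha_0=\alpha_0^{-1}$. As $m$ is odd, we get $\alpha=1$.
\end{proof}

\begin{theorem}\label{thm:rigid}
Let $g\geq2$ and $m=2g+1$. The curve
\[Y_g\colon\quad y^2=(t^{6m}+t^{-6m})\,T_m(x)+\tfrac94\]
over $\CC(t)$ has genus $g$, is not isotrivial, and its geometric automorphism group has order two. It has at least $44g+23$ rational points. These are defined over $\overline{\QQ}(t)$ and form $22g+12$ orbits.
\end{theorem}

\begin{proof}
Put $s=t^m$ and $\tau=s^6$. The curve $Y_g$ is geometrically isomorphic to $y^2=T_m(x)+\mu$, where $\mu=\frac94(\tau+\tau^{-1})^{-1}$ is non-constant. Consider the corresponding family of double covers of $\PP^1$ over the $\mu$-line. The fibres with $\mu\neq\pm2$ are smooth of genus $g$. The polynomials $T_m\pm2$ have odd degree and $g$ double roots, and no root of higher multiplicity. So the fibres with $\mu=\pm2$ are irreducible nodal curves, hence stable and singular. By Lemma \ref{lem:iso} the curve $Y_g$ is not isotrivial, and Lemma \ref{lem:aut} gives its automorphism group.

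By Proposition \ref{prop:22}, the expression $u+u^{-1}$ takes exactly $11$ values on $\mathcal U$. For each of them, Lemma \ref{lem:split} gives $m$ distinct solutions $x\in\overline{\QQ}(t)$ of $T_m(x)=u+u^{-1}$. At such an $x$ the equation of $Y_g$ becomes $y^2=\Phi(\tau,u)$, and the right-hand side is a non-zero square. We obtain $11m$ pairs of points exchanged by the hyperelliptic involution. Together with the point at infinity, this makes $22m+1=44g+23$ points in $11m+1=22g+12$ orbits.
\end{proof}

\section{Plane curves}\label{sec:plane}

In this section we apply a Chebyshev polynomial to both coordinates, as Chmutov did to construct surfaces with many nodes \cite{Chm}. Our curves are the preimages of the lines through the origin.

\begin{theorem}\label{thm:plane}
Let $d\geq4$. The projective closure of the affine curve
\[Z_d\colon\quad T_d(y)=(t^d+t^{-d})\,T_d(x)\]
over $\CC(t)$ is a smooth non-isotrivial plane curve of degree $d$ with at least $5d^2$ rational points. These points are defined over $\overline{\QQ}(t)$.
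\end{theorem}

\begin{proof}
Consider the family of projective plane curves $T_d(y)=\lambda T_d(x)$, with $\lambda\neq0$. Each member meets the line at infinity in the $d$ distinct points $y^d=\lambda x^d$, so it is smooth there. At an affine singular point we have $T_d'(x)=T_d'(y)=0$. Then $T_d(x),T_d(y)\in\{\pm2\}$, and so $\lambda=\pm1$. Such a singular point is a node, since the roots of $T_d'$ are simple. A nodal plane curve of degree $d\geq4$ has ample dualizing sheaf $\mathcal O(d-3)$, so all the members are stable. The member with $\lambda=1$ is singular at $(x_0,x_0)$ for any root $x_0$ of $T_d'$. Hence $Z_d$ is smooth, and it is not isotrivial by Lemma \ref{lem:iso}.

Put $\tau=t^d$, and let $\rho$ be a primitive sixth root of unity, so that $\rho+\rho^{-1}=1$. The five pairs
\[(u,v)=(i,i),\quad\pm(\rho,\tau),\quad\pm(i\tau,i\tau^2)\]
satisfy
\[v+v^{-1}=(\tau+\tau^{-1})(u+u^{-1}).\]
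For the last two pairs this is the identity $\tau^2-\tau^{-2}=(\tau+\tau^{-1})(\tau-\tau^{-1})$. In each pair we have $u^2\neq1$ and $v^2\neq1$. By Lemma \ref{lem:split}, the equations
\[T_d(x)=u+u^{-1},\qquad T_d(y)=v+v^{-1}\]
have $d^2$ solutions $(x,y)$ over $\overline{\QQ}(t)$, and all of them lie on $Z_d$. The five values of $u+u^{-1}$ are $0$, $\pm1$ and $\pm i(\tau-\tau^{-1})$. They are distinct, so the five sets of points are disjoint.
\end{proof}

\section{Curves over number fields}\label{sec:nf}

We conclude by specializing the parameter $t$. Fix a projective embedding of $\overline M_g$ over $\QQ$, and let $H$ be the associated absolute multiplicative height.

\begin{proposition}\label{prop:spec}
Let $C$ be a non-isotrivial curve of genus $g\geq2$ over $\overline{\QQ}(t)$ with at least $N$ rational points. There are a number field $K$ and $\delta>0$ with the following property. For $B$ large, at least $B^\delta$ points of $M_g(K)$ of height at most $B$ are represented by curves over $K$ which have at least $N$ rational points and the same number of geometric automorphisms as $C$.
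\end{proposition}

\begin{proof}
Choose $K$ such that $C$ and $N$ of its points are defined over $K(t)$. They extend to a smooth projective family with $N$ disjoint sections over a non-empty open subset $U\subseteq\mathbb A^1_K$. The automorphism scheme of this family is finite over $U$. After shrinking $U$ it is \'etale, so all the geometric fibres have the same number of automorphisms.

The moduli map extends to a non-constant morphism $f\colon\PP^1_K\to\overline M_g$. Its fibres have bounded cardinality, and there are constants $A,D>0$ such that $H(f(t_0))\leq At_0^D$ for every positive integer $t_0$. The fibres over the positive integers $t_0\in U$ with $t_0\leq(B/A)^{1/D}$ give the statement for any $\delta<1/D$.
\end{proof}

\begin{corollary}\label{cor:nf}
The conclusion of Proposition \ref{prop:spec} holds for each of the following classes of curves:
\begin{itemize}
\item curves of any genus $g\geq2$, with $N=44(g+1)$;
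\item curves of any genus $g\geq2$ with exactly two automorphisms, with $N=44g+23$;
\item smooth plane curves of any degree $d\geq4$, with $N=5d^2$.
\end{itemize}
In particular, $N(g)\geq44(g+1)$ and $\nu(g)\geq22g+12$ for every $g\geq2$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop:spec} to the curves $X_g$, $Y_g$ and $Z_d$. In the last case all but finitely many specializations are smooth plane curves. For the bound on $\nu(g)$, note that a group of order two has at least $22g+12$ orbits on a set with at least $44g+23$ elements.
\end{proof}

\end{document}
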